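# Weyl's law and Poisson statistics for Liouville quantum gravity near criticality

Claude

*Autonomous unpublished manuscript*

**Summary.** We consider the Dirichlet spectrum of Liouville Brownian motion in a domain $D$ as the parameter $\gamma$ increases to its critical value $2$. We prove that the counting function satisfies $N_\gamma(\lambda)/\lambda\to\mu'(D)/\pi$ when $\gamma\uparrow2$ and $\lambda\to\infty$ at arbitrary relative speeds, where $\mu'$ is the critical Liouville measure. At bounded energies we identify the whole limit. The eigenvalues converge, without rescaling, to a homogeneous Poisson process of rate $\mu'(D)/\pi$, and the eigenfunctions concentrate at independent points sampled from $\mu'$.

## 1. Introduction

Let $D\subset\mathbb C$ be a bounded simply connected domain, with Green function $g(x,y)=\log\frac1{|x-y|}+O(1)$. Let $h$ be the Gaussian free field with covariance $g$, and $h_\epsilon$ its circle averages. For $0<\gamma<2$, the Liouville measure [10] is
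$$\mu_\gamma(dx):=\lim_{\epsilon\to0}\epsilon^{\gamma^2/2}e^{\gamma h_\epsilon(x)}\,dx .$$
Liouville Brownian motion [3, 11] is planar Brownian motion time-changed by $\mu_\gamma$. When killed on $\partial D$, it has a discrete spectrum $0<\lambda_1\le\lambda_2\le\cdots$ [1, 13]. Its eigenfunctions $f_n$, normalized in $L^2(\mu_\gamma)$, solve $-\frac12\Delta f_n=\lambda_nf_n\mu_\gamma$.

Write $N_\gamma(\lambda):=\#\{n:\lambda_n\le\lambda\}$. Berestycki and Wong [7] proved that, for each fixed $\gamma<2$,
$$\lim_{\lambda\to\infty}\frac{N_\gamma(\lambda)}{\lambda}=c_\gamma\,\mu_\gamma(D)\quad\text{in probability},\qquad c_\gamma:=\frac1{\pi(2-\gamma^2/2)}. \tag{1.1}$$
Still for fixed $\gamma$, Berestycki and Klein [5] obtained a second-order expansion of the annealed heat trace, and Cai [8] proved that the spectrum is simple.

As $\gamma\uparrow2$, the constant $c_\gamma$ diverges and $\mu_\gamma$ vanishes. The role of $\mu_\gamma$ is taken over by the critical measure [9], which charges every non-empty open set:
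$$\mu'(dx):=\lim_{\epsilon\to0}\big(2\log\tfrac1\epsilon-h_\epsilon(x)\big)\,\epsilon^2e^{2h_\epsilon(x)}\,dx .$$
Aru, Powell and Sepúlveda [2] (see also [16]) showed that
$$\frac{\mu_\gamma}{2-\gamma}\to2\mu'\qquad\text{vaguely on }D\text{, in probability}. \tag{1.2}$$

Berestycki and Wong [7, Section 1.2] ask what becomes of (1.1), and of their conjectures on eigenvalues and eigenfunctions, at criticality. The question of a critical Weyl law is raised again in [4, Problem 4.4]. Wong [20, Theorem 1.7] recently proved that the critical Liouville Brownian motion of Rhodes and Vargas [17] has $0$ in its essential spectrum. So there is no counting function at $\gamma=2$ itself. What remains is whether the Weyl law holds up to the critical point, and what the subcritical spectra converge to.

We answer both questions. First,
$$\frac{N_\gamma(\lambda)}\lambda\to\frac{\mu'(D)}\pi\qquad\text{in probability, as }(\gamma,\lambda)\to(2,\infty).$$
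A diagonal argument based on (1.1) can give this only when $\lambda$ grows sufficiently fast, at an unspecified rate. Second, for fixed $\lambda$, the variable $N_\gamma(\lambda)$ is asymptotically Poisson with mean $\lambda\mu'(D)/\pi$. For instance,
$$\lim_{\gamma\uparrow2}\mathbb P(\lambda_1>t)=\mathbb E\big[e^{-t\mu'(D)/\pi}\big],\qquad t\ge0 .$$

Our informal picture of a barrier comes from the work of Hu and Shi [12] on slow random walks on trees. They place a barrier where the product of invariant weight and resistance exceeds a parameter $r$. They show that the total weight below the barrier is a constant times $D_\infty\log r$, with $D_\infty$ the limit of the derivative martingale. They also exploit the fact that this weight hardly changes when the barrier is moved. In our setting, the trace of the resolvent is a partition function of this kind, and $\mu'(D)$ replaces $D_\infty$.

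Two ingredients of the proof are borrowed. Computing a trace under the rooted measure, with the help of path decompositions, is the approach of [7]. Deriving Poisson statistics from independent boxes, each carrying at most one relevant eigenvalue, is the scheme of Molchanov [15] and Minami [14].

## 2. The barrier, and statement of results

**Theorem 2.1.** *For any sequences $\gamma_j\uparrow2$ and $E_j\to\infty$,*
$$\frac{N_{\gamma_j}(E_j)}{E_j}\to\frac{\mu'(D)}\pi\qquad\text{in probability}.$$

Given $h$, let $(\lambda_n^*,x_n^*)_{n\ge1}$, with $\lambda_1^*<\lambda_2^*<\cdots$, be the points of a Poisson process on $(0,\infty)\times D$ with intensity $\frac1\pi\,d\lambda\otimes\mu'(dx)$.

**Theorem 2.2.** *As $\gamma\uparrow2$, jointly with $h$,*
$$\big(\lambda_n,\ f_n^2\mu_\gamma\big)_{n\ge1}\to\big(\lambda_n^*,\ \delta_{x_n^*}\big)_{n\ge1}\qquad\text{in law}.$$
*The topology is the product topology, with weak convergence for probability measures on $\overline D$.*

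**Corollary 2.3.** *Put $\lambda_0:=0$. As $\gamma\uparrow2$, the normalized gaps $c_\gamma\mu_\gamma(D)(\lambda_n-\lambda_{n-1})$, $n\ge1$, converge in law to independent standard exponential variables, independent of $h$.*

It is conjectured in [7] that the gaps follow GOE statistics, that the eigenfunctions equidistribute, and that the spectrum determines $h$. In the critical limit, the gaps are exponential, the eigenfunctions are point masses, and the spectrum reveals only the area $\mu'(D)$. We make no claim about these conjectures for fixed $\gamma$.

We now describe the proof. By scaling, we assume that $D$ is contained in the unit disc $\mathbb D$. We write $\mu:=\mu_\gamma$, $\mathsf m:=\mu'/\pi$, and
$$Q:=\frac2\gamma+\frac\gamma2,\qquad a:=Q-\gamma,\qquad \ell:=(\log a)^2,\qquad M:=\ell^4 .$$
Thus $a\sim2-\gamma$ and $c_\gamma=1/(\pi\gamma a)$. Let $s$ be the multiple of $\log2$ closest to $a^{-1/2}$, and let $u:=3s$.

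For an open set $U\subset D$, let $g_U$ be its Green function, extended by zero, and let $\mathcal G_U$ be the operator on $L^2(\mu)$ with kernel $g_U/\pi$. Almost surely, the masses of discs are bounded by a constant times a positive power of their radii. Hence $g_U(x,\cdot)\in L^2(\mu)$, and $\mathcal G_U$ is Hilbert–Schmidt. Its non-zero eigenvalues are the inverses of the Dirichlet eigenvalues $\lambda_n(U)$.

For $x\in U$ and $\lambda>0$, define
$$\varrho^U_\lambda(x):=\sup_{f\in L^2(\mu)}\Big\{2\int g_U(x,\cdot)f\,d\mu-\iint g_U(y,z)f(y)f(z)\,\mu(dy)\mu(dz)-\frac\pi\lambda\int f^2d\mu\Big\}. \tag{2.1}$$
This is the position of our **barrier**. Informally, it is the resistance from $\partial U$ to the last scale around $x$ at which mass times resistance exceeds $1/\lambda$.

The supremum equals $\frac1\pi\langle g_U(x,\cdot),(\mathcal G_U+\lambda^{-1})^{-1}g_U(x,\cdot)\rangle$. Consequently,
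$$\frac1\pi\int_U\varrho_\lambda^U\,d\mu=\sum_n\Big(\frac1{\lambda_n(U)}-\frac1{\lambda+\lambda_n(U)}\Big).$$
We study the increments of this partition function: for $b>1$,
$$Y(U)=Y_{\lambda,b}(U):=\sum_n\Big(\frac1{\lambda+\lambda_n(U)}-\frac1{b\lambda+\lambda_n(U)}\Big)=\frac1\pi\int_U\big(\varrho^U_{b\lambda}-\varrho^U_\lambda\big)\,d\mu . \tag{2.2}$$

A **cell** $K$ is a non-empty intersection of $D$ with an open square of the dyadic grid of mesh $e^{-s}$. Fix a point $x_K$ in each cell. By the Markov property, $h$ is the sum of a field that is harmonic in every cell and of independent zero-boundary free fields in the cells. Let $\mathscr F$ be the $\sigma$-field generated by the harmonic part. Given $\mathscr F$, the measures $\mu|_K$ are independent. The grid itself has no mass.

Since $\mathbb E\mu(D)$ is of order $1$ while $\mu(D)$ is typically of order $a$, expectations need to be truncated. We set
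$$A:=\big\{\mathbb E[\mu(D)\,|\,\mathscr F]\le1/a\big\},\qquad \chi(y):=\big(1-y^+/M\big)^+,\qquad\chi_K:=\chi(\log\mu(K)).$$
Then $\mathbb P(A)\to1$, and all the $\chi_K$ equal $1$ when $\mu(D)\le1$.

Both theorems rest on the following two propositions. The first computes the density of states of a cell. The second says that a cell contributes no more to (2.2) than a single eigenvalue could.

**Proposition 2.4.** *Fix $b>1$ and $\underline\lambda>0$. As $\gamma\uparrow2$, uniformly in $\lambda\ge\underline\lambda$,*
$$\mathbb E\Big[\mathbf 1_A\sum_K\Big|\,\mathbb E\big[\chi_K\big(Y(K)-c_\gamma\mu(K)\log b\big)\,\big|\,\mathscr F\big]\Big|\Big]\to0 .$$

**Proposition 2.5.** *Under the same conditions,*
$$\mathbb E\Big[\mathbf 1_A\sum_K\chi_K\Big(Y(K)-\frac1\lambda-a\Big)^+\Big]\to0 .$$

The remaining sections are as follows.

- Section 3, environment: preliminaries on the rooted measure.
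- Section 4, environment: masses of the cells.
- Section 5, resolvent: position of the barrier.
- Section 6, resolvent: proof of Proposition 2.4.
- Section 7, resolvent: proof of Proposition 2.5.
- Section 8, spectrum: proofs of Theorems 2.1 and 2.2, and of Corollary 2.3.

Throughout, $\gamma$ is sufficiently close to $2$. Constants $C$ and $c$ may depend on $D$, $b$ and $\underline\lambda$, but not on $\gamma$, $\lambda$ or the point $x$. A quantity is **negligible** if it is $O(a^n)$ for every $n$, with the same uniformity; an example is $a^{-C}e^{-c\ell}$. An event is negligible if its probability is.

## 3. Environment: preliminaries on the rooted measure

### 3.1. Brownian motion with a small drift

Let $W$ be a Brownian motion with drift $a$, started at $v$. Let $I$ be its overall minimum, attained at time $\tau$. Let $T_y:=\sup\{t:W_t\le y\}$, with $\sup\varnothing:=0$. Let $R$ be the modulus of a three-dimensional Brownian motion started at $0$, with a drift of norm $a$.

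**Fact 3.1** (Williams [19], Rogers and Pitman [18]).

(i) *The variable $v-I$ is exponential with rate $2a$. Given $I$, the path before $\tau$ is a Brownian motion with drift $-a$ stopped at $I$, and $W_{\tau+\cdot}-I$ is an independent copy of $R$.*

(ii) *Given $\{I\le y\}$, the process $W_{T_y+\cdot}-y$ is a copy of $R$. The last passage times of $R$ are jointly distributed as the first passage times of a Brownian motion with drift $a$.*

(iii) *For $y<v$, given $\{I\ge y\}$, the process $W-y$ is a diffusion with drift $a\coth(a\,\cdot)$, as is $R$. It stochastically dominates $R$, which dominates a three-dimensional Bessel process started at $0$.*

The first passage time over a distance $r$ has mean $r/a$ and variance $r/a^3$. Also, $\mathbb Ee^{-R_t}\le e^{-at/2}+e^{-a^2t/8}$. Hence, for all $v,y$ and $0\le r\le1/a$,
$$\mathbb E\tau^2+\mathbb E(T_{y+r}-T_y)^2\le Ca^{-4},\qquad\mathbb E\int_0^\infty(1+t^2)e^{-R_t}dt\le Ca^{-6}. \tag{3.1}$$

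The Bessel process visits $[0,y]$ after time $r$ with probability at most $y/\sqrt r$. So for $|v|\le M$,
$$\mathbb P(I\ge-M)\le4aM,\qquad\mathbb P(I\ge-M,\ T_M\ge r)\le CaM^2r^{-1/2}. \tag{3.2}$$

By (i) and (ii), $\mathbb E[T_y\,|\,I]=a^{-1}(v+y-2I)\mathbf 1_{\{I\le y\}}$. Therefore, for bounded Borel $\varphi$, the function $y\mapsto\mathbb E[T_y\varphi(I)]$ is absolutely continuous, and
$$\frac d{dy}\mathbb E[T_y\varphi(I)]=\frac1a\mathbb E[\varphi(I);\,I<y]+2(v-y)^+e^{-2a(v-y)}\varphi(y). \tag{3.3}$$
Since $2(v-y)^+e^{-2a(v-y)}\le a^{-1}\mathbb P(I\ge y)$, we get, for all $v,y$ and $r\ge0$,
$$\mathbb E[T_{y+r}-T_y;\ I\ge-M]\le\frac ra\,\mathbb P(I\ge-M). \tag{3.4}$$

### 3.2. The potential seen from a point

We recall some standard facts, which can be found in [6, 10]. Fix $x\in D$, and let $\Phi_x:\mathbb D\to D$ be a conformal map with $\Phi_x(0)=x$. Write $\mathrm{cr}(x):=|\Phi_x'(0)|\le1$. Under $\mathbb P_x$, let $h$ be a free field plus $\gamma g(x,\cdot)$. The analogue of the many-to-one formula is
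$$\mathbb E\int F(x,h)\,\mu(dx)=\int_D\mathrm{cr}(x)^{\gamma^2/2}\,\mathbb E_x[F(x,h)]\,dx . \tag{3.5}$$

Let $U_t:=\{y:g(x,y)>t\}=\Phi_x(e^{-t}\mathbb D)$. We define the **potential** by
$$W_t:=Qt-Q\log\mathrm{cr}(x)-\big(\text{average of }h\circ\Phi_x\text{ on }\{|z|=e^{-t}\}\big),\qquad I_t:=\inf_{[t,\infty)}W .$$
Under $\mathbb P_x$, it is a Brownian motion with drift $a$, started at $-Q\log\mathrm{cr}(x)\ge0$. It is independent of the lateral field, which is $h\circ\Phi_x$ minus its radial part.

By conformal covariance,
$$\mu(dy)=e^{-\gamma W_{g(x,y)}}\mu^\circ(dy),$$
where $\mu^\circ$ is a function of the lateral field. By Koebe's distortion theorem, $\mu^\circ$ is comparable on $U_1$, within universal constants, to the image of the corresponding measure for the pair $(\mathbb D,0)$. A first moment computation in the disc then gives, for $\psi\ge0$,
$$\mathbb E_x\Big[\int_{U_1}\psi(g(x,y))\,\mu(dy)\,\Big|\,W\Big]\le C\int_1^\infty\psi(t)e^{-\gamma W_t}dt . \tag{3.6}$$

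For lower bounds on $\mu^\circ$, we adapt the usual proof that chaos has negative moments.

**Lemma 3.2.** *Let $\mathscr E$ be a set of measures on $\frac12\mathbb D$, possibly depending on $\gamma$. Assume that the Liouville measure of $\mathbb D$, restricted to $\frac12\mathbb D$, belongs to $\mathscr E$ with probability at least $\frac12$. For $t\ge1$, there exist random variables $J,Z\ge1$, a measure $\nu\in\mathscr E$ and a similarity $\Psi$ of ratio $e^{-t}/(10J)$, jointly independent of $W$, such that*
$$\Phi_x\circ\Psi(\mathbb D)\subset U_t\setminus U_{t+1},\qquad(\Phi_x\circ\Psi)_*\nu\le Z\mu^\circ .$$
*All moments of $J$ and $Z$ are bounded uniformly in $x$, $t$ and $\gamma$.*

*Proof.* It is enough to treat $(\mathbb D,0)$. Add to the lateral field an independent radial Brownian motion $\beta$, so as to obtain a free field $\hat h$ independent of $W$.

For each $k\ge1$, fix $k$ disjoint discs of radius $e^{-t}/(10k)$ in the annulus $U_t\setminus U_{t+1}$. In these discs, $\hat h$ is a harmonic function $\mathfrak h_k$ plus independent zero-boundary fields. Let $J$ be the least $k$ for which the rescaled Liouville measure of one of these $k$ fields belongs to $\mathscr E$, and let $\nu$ be that measure. Then $\mathbb P(J>k)\le2^{-k}$.

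The domination holds with $Z:=Z_J$, where
$$Z_k:=(10k)^{\gamma Q}\exp\big(\gamma\sup|\mathfrak h_k(z)-\beta_{t'}|\big).$$
The supremum is over $t'\in[t,t+1]$ and over $z$ in the concentric discs of half the radius. On each such disc, it is the supremum of a Gaussian field with variance $O(\log2k)$ and with expected oscillation $O(1)$. The Borell–TIS inequality gives $\mathbb EZ_k^p\le C_pk^{C_p}$, and we conclude by the Cauchy–Schwarz inequality. $\square$

By (1.2), we may take $\mathscr E=\{\nu:\nu(\frac12\mathbb D)\ge ca\}$. This gives, for $t\ge1$ and $p>0$,
$$\mathbb E_x\big[\mu^\circ(U_t\setminus U_{t+1})^{-p}\big]\le C_p\,a^{-p}. \tag{3.7}$$

**Lemma 3.3.** *Let $t\ge1$. Outside a $\mathbb P_x$-negligible event, uniformly in $t$:*

(i) $|\log\mu(U_t)+\gamma I_t|\le\ell$;

(ii) *$W>-\ell$ on $[0,1]$, and if $W$ hits $-\ell$ before time $t$, then $\mu(D\setminus U_{t+1})>e^{\ell/2}$.*

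*Proof.* By (3.6), Fact 3.1 and (3.1), the mean of $e^{\gamma I_t}\mu(U_t)$ is at most $Ca^{-6}$. Let $\tau\ge t$ be the time at which $I_t$ is attained, and $R:=W_{\tau+\cdot}-I_t$. Then
$$e^{\gamma I_t}\mu(U_t)\ge e^{-\gamma\max_{[0,1]}R}\,\mu^\circ(U_\tau\setminus U_{\tau+1}). \tag{3.8}$$
By (3.7), the inverse of the right-hand side has mean at most $C/a$. Markov's inequality gives (i).

The first assertion of (ii) is a Gaussian tail bound. For the second, argue as in (3.8), with the hitting time of $-\ell$ in place of $\tau$. $\square$

**Lemma 3.4.** *The measure $\mathsf m$ is finite, and $c_\gamma\mu\to\mathsf m$ weakly on $\overline D$, in probability. In particular, $\mathbb P(\mu(D)\le1)\to1$.*

*Proof.* By (3.8), (3.7) and Fact 3.1(i),
$$\mathbb E_x\big[(\mu(D)/a)^{-1/4}\big]\le C\,\mathbb E_x\big[e^{\gamma I_1/4}\big]\le\frac{Ca}{\mathrm{cr}(x)},$$
where we used $\gamma Q\le4$. So (3.5) yields
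$$\mathbb E\Big[\frac{\mu(S)}a\Big(\frac{\mu(D)}a\Big)^{-1/4}\Big]\le C\,\mathrm{Leb}(S)$$
for every Borel set $S\subset D$. Taking $S=D$ shows that $\mu(D)/a$ is tight. Taking for $S$ the complement of a large compact set shows that no mass escapes to the boundary. The lemma now follows from (1.2). $\square$

**Lemma 3.5.** *Let $D=\mathbb D$. With probability tending to $1$, there is a Borel set $S\subset\frac12\mathbb D$ such that*
$$\mu(S)\ge a^2,\qquad\iint_{S^2}\log\frac1{|y-z|}\,\mu(dy)\mu(dz)\le\frac s2\,\mu(S)^2 .$$

*Proof.* Let $S$ be the set of $x\in\frac12\mathbb D$ such that $\int_{U_{s/4}}g(x,\cdot)\,d\mu\le a^2$. By (3.6), Fact 3.1(iii) and (3.1), this integral has negligible $\mathbb P_x$-mean on $\{I_{s/4}>\ell\}$. By Lemma 3.3, $\mu(\mathbb D)\le1$ implies $I_0\ge-M$, outside a negligible event. So (3.5) and (3.2) give
$$\mathbb E\big[\mu(\tfrac12\mathbb D\setminus S);\ \mu(\mathbb D)\le1\big]\le CaM^2s^{-1/2}=o(a).$$
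By Lemma 3.4, $\mu(S)\ge a^2$ with probability tending to $1$.

On that event, $\int_Sg(x,\cdot)\,d\mu\le(\frac s4+1)\mu(S)$ for every $x\in S$. Finally, $\log\frac1{|y-z|}\le g(y,z)+1$ on $\frac12\mathbb D$. $\square$

## 4. Environment: masses of the cells

Let $d(x):=\log(2/\mathrm{dist}(x,\text{grid}))$. We call $x$ **central** if $\mathrm{cr}(x)\ge e^{-\ell/3}$ and $d(x)\le s+\ell$. Then
$$\int_{\{x\text{ not central}\}}\mathrm{cr}(x)^{\gamma^2/2}\,(1+d(x))\,dx\quad\text{is negligible}. \tag{4.1}$$

Under $\mathbb P_x$, the letter $K$ denotes the cell containing $x$. If $x$ is central, then $0\le W_0\le\ell$ and
$$U_{2s}\subset K\subset U_{s/2}.$$
Indeed, $\log\frac{\mathrm{cr}(x)}{4|x-y|}\le g(x,y)\le\log\frac2{|x-y|}$. We introduce the events
$$B:=\{W\ge-\ell\text{ on }[0,s/3]\},\qquad B':=\{I_u\ge-M\}.$$

**Lemma 4.1.** *Let $x$ be central. Outside a $\mathbb P_x$-negligible event,*
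$$A\subset B,\qquad\{\chi_K>0\}\subset B',\qquad A\cap\{\chi_K>0\}\subset\{I_0\ge-M\},\qquad\{\mu(K)>a^{10}\}\subset\{I_{s/2}\le\ell\}.$$
*Moreover,*
$$\mathbb P_x(B)\le C\ell s^{-1/2},\qquad\mathbb E_x\big[|W_u|+M;\,B\big]\le C\ell,\qquad\mathbb P_x(B\cap B')\le Ca\ell. \tag{4.2}$$

*Proof.* The function $g(x,\cdot)$ is harmonic in the cells other than $K$. So, given $\mathscr F$, the law of $\mu|_{D\setminus K}$ is the same under $\mathbb P_x$ as under $\mathbb P$. On $A$, Markov's inequality gives $\mu(D\setminus K)\le e^{\ell/2}$ outside a negligible event. Since $\chi_K>0$ means $\mu(K)<e^M$, the four inclusions follow from Lemma 3.3.

As $as\le1$, the first bound in (4.2) follows from the reflection principle. Optional stopping gives $\mathbb E_x[W_{s/3}+\ell;B]\le2\ell+1$. The increment $W_u-W_{s/3}$ is independent of $B$, and $M+\mathbb E_x|W_u-W_{s/3}|\le C\sqrt s$. This proves the second bound. The third follows because $\mathbb P_x(B'\,|\,W_t,t\le u)\le2a(W_u+M)^+$. $\square$

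**Lemma 4.2.** *Let $m_K:=c_\gamma\mathbb E[\chi_K\mu(K)\,|\,\mathscr F]$. In probability, $\max_Km_K\to0$, and $\sum_Km_K\delta_{x_K}\to\mathsf m$ weakly.*

*Proof.* Call $K$ **heavy** if $\mu(K)>a^{10}$, and **light** otherwise. By (3.5), (4.1), Lemma 4.1 and (3.2),
$$c_\gamma\,\mathbb E\Big[\mathbf 1_A\sum_{K\text{ heavy}}\chi_K\mu(K)\Big]\le CM^2s^{-1/2}\to0 .$$
So heavy cells can be removed both from $c_\gamma\mu$ and from the definition of $m_K$.

The variables $c_\gamma\mu(K)\mathbf 1_{\{K\text{ light}\}}$ are independent given $\mathscr F$, and are bounded by $Ca^9$. The sum of their conditional variances has mean at most $Ca^8$. We conclude by Lemma 3.4. $\square$

## 5. Resolvent: position of the barrier

The quantity $\varrho_\lambda^U(x)$ is non-negative and non-decreasing in $\lambda$. Replacing $f$ by $\lambda f$ in (2.1) shows that it depends on $(\lambda,\mu)$ only through the measure $\lambda\mu|_U$.

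**Lemma 5.1.** (i) *If $x\in U\subset U'$, then $0\le\varrho^{U'}_\lambda(x)-\varrho^U_\lambda(x)\le(g_{U'}-g_U)(x,x)$.*

(ii) *For $t\ge u$,*
$$u+\varrho_\lambda^{U_u}(x)\le t+\frac\lambda\pi\int_{U_t}(g(x,y)-t)^2\,\mu(dy).$$

*Proof.* (i) The function $r^U_\lambda(x,\cdot):=\frac1\pi(1+\lambda\mathcal G_U)^{-1}g_U(x,\cdot)$ is the resolvent density of the time-changed motion killed outside $U$. We have $\varrho^U_\lambda(x)=\lambda\int g_U(x,\cdot)\,r^U_\lambda(x,\cdot)\,d\mu$. Both factors are non-negative and increase with $U$, which gives the lower bound.

The kernel $k:=g_{U'}-g_U$ is positive semi-definite. Hence $2\int k(x,\cdot)f\,d\mu-\iint k\,f\otimes f\,d\mu^{\otimes2}\le k(x,x)$. Inserting this in (2.1) gives the upper bound.

(ii) On $U_u$, write $g_{U_u}(x,\cdot)=w+(g(x,\cdot)-t)^+$, where $w:=\min(g(x,\cdot),t)-u$. The function $w$ is the $g_{U_u}$-potential of the harmonic measure of $\partial U_t$ seen from $x$. That measure has energy $t-u$, so
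$$2\int_{U_u}wf\,d\mu\le t-u+\iint g_{U_u}\,f\otimes f\,d\mu^{\otimes2}.$$
For the other term, use $2(g-t)^+f\le\frac\lambda\pi((g-t)^+)^2+\frac\pi\lambda f^2$. $\square$

From now on, last passage times refer to the path after time $u$:
$$T_y:=\sup\{t\ge u:W_t\le y\},\qquad\sup\varnothing:=u .$$
For $\theta\in\mathbb R$, put $F_\theta:=u+\varrho^{U_u}_{\exp(\gamma\theta)}(x)$. The next lemma locates the barrier between two last passage times.

**Lemma 5.2.** *For all $x\in D$ and $\theta\in\mathbb R$,*
$$T_{\theta-\ell}-s-\varepsilon\le F_\theta\le T_{\theta+\ell}+\varepsilon,$$
*where $\varepsilon\ge0$, and $\mathbb E_x[\varepsilon\,|\,W_t,t\le u]$ is bounded by a deterministic negligible quantity.*

*Proof.* Apply Lemma 5.1(ii) with $t=T_{\theta+\ell}$. By Fact 3.1(ii) and (iii), the process $W_{t+\cdot}-\theta-\ell$ dominates a copy of $R$. By (3.6) and (3.1), the last term in Lemma 5.1(ii) has conditional mean at most $Ca^{-6}e^{-\gamma\ell}$. This is the upper bound.

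For the lower bound, let $t:=T_{\theta-\ell}$. We may assume $t>u$, so that $R:=W_{t+\cdot}-\theta+\ell$ is as in Fact 3.1(ii). Condition on $W$, and apply Lemma 3.2, with $\mathscr E$ the set of measures satisfying the conclusion of Lemma 3.5.

Let $\sigma$ be the image of $\nu|_S/\nu(S)$ under $\Phi_x\circ\Psi$, and let $f:=d\sigma/d\mu$. Since $g_{U_u}(\Phi_x(z),\Phi_x(z'))\le\log\frac{2e^{-u}}{|z-z'|}$, we have
$$\int g_{U_u}(x,\cdot)\,d\sigma\ge t-u,\qquad\iint g_{U_u}\,d\sigma^{\otimes2}\le t-u+\log(20J)+\frac s2 .$$
Furthermore,
$$e^{-\gamma\theta}\int f^2d\mu\le e^{-\gamma\theta}\|f\|_\infty\le Za^{-2}e^{-\gamma\ell}e^{\gamma\max_{[0,1]}R}.$$
The right-hand side has negligible mean, and so does $(\log(20J)-s/2)^+$. Using $f$ in (2.1) completes the proof. $\square$

We fix the notation for the next two sections:
$$\theta:=\frac{\log\lambda}\gamma,\qquad\eta:=\frac{\log b}\gamma,\qquad\Delta(x):=\varrho^K_{b\lambda}(x)-\varrho_\lambda^K(x),\qquad\Gamma:=T_{\theta+2\ell}-T_{\theta-\ell}+4s .$$
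Note that $\theta\ge-C$, that $Y(K)=\frac1\pi\int_K\Delta\,d\mu$, and that $c_\gamma\log b=\eta/(\pi a)$. The symbol $\varepsilon$ stands for any variable with the property stated in Lemma 5.2.

We have $(g-g_{U_u})(x,x)=u$. So, for central $x$, Lemmas 5.1(i) and 5.2 give
$$|\Delta-(F_{\theta+\eta}-F_\theta)|\le u,\qquad0\le\Delta\le\Gamma+\varepsilon,\qquad|F_\theta-T_\theta|\le\Gamma+\varepsilon . \tag{5.1}$$

For any $x$ off the grid, the maximum principle gives
$$(g-g_K)(x,x)\le d(x). \tag{5.2}$$
Comparing both $K$ and $U_u$ with $D$, we get $\Delta\le\Gamma+\varepsilon+d(x)$. Also, $\mathbb E_x\Gamma^2\le Ca^{-4}$ by (3.1). In view of (4.1) and the Cauchy–Schwarz inequality, *non-central points and negligible events contribute negligibly to the expectations of $\Delta$ and $\Gamma$.* We discard them without further comment.

Finally, by (3.4), for any event $E$ determined by $(W_t,t\le u)$,
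$$\mathbb E_x[\Gamma;\,E\cap B']\le\frac{4\ell}a\,\mathbb P_x(E\cap B'). \tag{5.3}$$
Together with (4.2), this gives
$$\mathbb E_x[\Gamma;\,B\cap B']\le C\ell^2 . \tag{5.4}$$

## 6. Resolvent: proof of Proposition 2.4

Lemma 5.2 locates the barrier only up to a change of $\ell$ in the level, whereas we need its increment over a change of order $1$. The point of the proof is that the errors at the two levels cancel in mean.

Let $\iota_K$ be the sign of the conditional expectation in the proposition. It is $\mathscr F$-measurable, and the quantity to be bounded equals
$$\frac1\pi\,\mathbb E\Big[\mathbf 1_A\sum_K\iota_K\chi_K\int_K\Big(\Delta-\frac\eta a\Big)d\mu\Big].$$

For central $x$, let $\mathscr H$ be the $\sigma$-field generated by the lateral field and by $(W_t,t\le2s)$. It determines the field outside $U_{2s}$, so it contains $\mathscr F$. By (3.5) and Lemma 4.1, it suffices to prove that, uniformly in central $x$,
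$$\mathbb E_x\Big[\mathbf 1_B\,\Big|\,\mathbb E_x\big[\chi_K(\Delta-\eta/a)\,\big|\,\mathscr H\big]\Big|\Big]\to0 . \tag{6.1}$$

**Step 1: changing the truncation.** Put
$$\widetilde\chi:=\chi\Big(\max\big\{\log\mu(K\setminus U_{2s}),\ -\gamma I_{2s}\big\}\Big).$$
Outside a negligible event, $|\chi_K-\widetilde\chi|\le(\ell+1)/M$ by Lemma 3.3(i), and both variables vanish off $B'$.

By (5.1), (5.4) and (4.2), we may therefore replace $\chi_K$ by $\widetilde\chi$, and $\Delta$ by $F_{\theta+\eta}-F_\theta$, in (6.1). The error is at most $C\ell^3/M+Cua\ell$, which tends to $0$.

Writing $G_y:=F_y-T_y$, we are left with two terms:
$$\widetilde\chi\,\big(T_{\theta+\eta}-T_\theta-\eta/a\big)\qquad\text{and}\qquad\widetilde\chi\,\big(G_{\theta+\eta}-G_\theta\big).$$

**Step 2: the first term.** Condition on $\mathscr H$ and on $(W_t,t\le u)$, and let $v:=W_u$. Then $\widetilde\chi=\varphi(I_u)$, where $\varphi$ takes values in $[0,1]$, is $\frac2M$-Lipschitz, and is constant on $[0,\infty)$. By (3.3), the conditional mean of the first term is
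$$2\int_\theta^{\theta+\eta}\mathbf 1_{\{y<v\}}\int_y^v\Big(e^{-2a(v-y)}\varphi(y)-e^{-2a(v-z)}\varphi(z)\Big)\,dz\,dy .$$

Since $\theta\ge-C$, we have $|\varphi(y)-\varphi(z)|\le C/M$ in this integral. Its absolute value is thus at most $Ca(1+v^2)+C(1+|v|)/M$. By (4.2), the expectation of this bound on $B$ is at most $Cas+C\ell/M$, which tends to $0$.

**Step 3: the second term.** Let $\psi(t):=\min\{1,(t-2s)^+/s\}$, and consider the shift $W\mapsto W+\eta\psi$. It leaves $\mathscr H$-measurable variables unchanged. It raises the path by $\eta$ after time $u$, and multiplies $\mu|_{U_u}$ by $e^{-\gamma\eta}$. Hence
$$G_{\theta+\eta}(W+\eta\psi)=G_\theta(W).$$

Let $\widetilde\chi'$ be the shifted value of $\widetilde\chi$. Then $|\widetilde\chi'-\widetilde\chi|\le2\eta/M$. Also, $\widetilde\chi'$ vanishes off $B'$, because $M/\gamma+\eta<M$. By the Cameron–Martin formula,
$$\mathbb E_x[\widetilde\chi\,G_{\theta+\eta}\,|\,\mathscr H]=\mathbb E_x[\widetilde\chi'\,G_\theta\,L\,|\,\mathscr H],\qquad L:=\exp\Big(-\frac\eta s(W_{3s}-W_{2s}-as)-\frac{\eta^2}{2s}\Big).$$

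By (5.1), the contribution of the second term to (6.1) is at most
$$\mathbb E_x\Big[(\Gamma+\varepsilon)\Big(|L-1|+\frac{2\eta}M\Big);\ B\cap B'\Big].$$
The variable $L$ is determined by $(W_t,t\le u)$ and has bounded moments. Outside a negligible event, $|L-1|\le\ell s^{-1/2}$. By (5.4), the last display is at most $C\ell^2(\ell s^{-1/2}+1/M)$, which tends to $0$. This proves (6.1). $\square$

## 7. Resolvent: proof of Proposition 2.5

**Light cells.** If $\mu(K)\le a^{10}$, then $Y(K)\le a^5+\int_K(\Delta-a^{-5})^+d\mu$. For central $x$,
$$\mathbb E_x(\Delta-a^{-5})^+\le a^5\,\mathbb E_x\Gamma^2+\mathbb E_x\varepsilon\le Ca .$$
By (3.5), the contribution of the light cells tends to $0$.

**Heavy cells.** For $x\in K$, let $k(x):=\varrho^K_{b\lambda}(x)-5s$, and define
$$S_K:=\Big\{x\in K:\ \int_K\big(k(x)-g_K(x,y)\big)^+\mu(dy)\le a\Big\}.$$
Seen from a point of $S_K$, almost all the mass of the cell lies near the barrier or beyond it.

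Suppose $\mu(S_K)>0$. Use $f=\mathbf 1_{S_K}/\mu(S_K)$ in (2.1), and integrate over $x\in S_K$:
$$\int_{S_K}\varrho^K_\lambda\,d\mu\ \ge\ \frac1{\mu(S_K)}\iint_{S_K^2}g_K\,d\mu^{\otimes2}-\frac\pi\lambda\ \ge\ \int_{S_K}k\,d\mu-a-\frac\pi\lambda .$$
Consequently, whether or not $\mu(S_K)>0$,
$$Y(K)\le\frac1\lambda+a+2s\,\mu(K)+\int_{K\setminus S_K}\Delta\,d\mu .$$

By Lemma 4.1, the terms $2s\mu(K)$ contribute at most $Csa\ell$, which tends to $0$. Let $\kappa:=\inf\{t\ge s/2:W_t\le\ell\}$. By Lemma 4.1 and (5.1), it remains to show that, uniformly in central $x$,
$$\mathbb E_x\big[\Gamma;\ B,\ I_0\ge-M,\ \kappa<\infty,\ x\notin S_K\big]\to0 . \tag{7.1}$$
We distinguish three cases.

**(i) Case $\kappa\le u$.** Apply (5.3) to $E:=\{\kappa\le u,\ \min_{[0,u]}W\ge-M\}$. By (3.2), $\mathbb P_x(E\cap B')\le CaM^2s^{-1/2}$. The contribution to (7.1) is at most $C\ell M^2s^{-1/2}$.

**(ii) Case $u<\kappa<\infty$ and $T_{\theta+2\ell}>\kappa+s$.** The process $W_{\kappa+\cdot}$ starts at $\ell$ and is independent of the past. Let $I'$ and $T'_y$ be its minimum and its last passage times, as in Section 3.1.

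If $I'\le\theta-\ell$, then $T_{\theta+2\ell}-T_{\theta-\ell}=T'_{\theta+2\ell}-T'_{\theta-\ell}$. Otherwise $\theta<2\ell$, so that $T'_M\ge T'_{\theta+2\ell}>s$. In both situations,
$$\Gamma\le\big(T'_{\theta+2\ell}-T'_{\theta-\ell}+4s\big)+(\kappa-u)\mathbf 1_{\{T'_M>s\}}.$$

Given $(W_t,t\le u)$, the mean of $(\kappa-u)\mathbf 1_{\{u<\kappa<\infty\}}$ is at most $|W_u|/a$. Since $I'\ge-M$ on the event in (7.1), we can apply (3.4) and (3.2) after time $\kappa$. By (4.2), the contribution to (7.1) is at most
$$\mathbb P_x(B)\cdot\frac{4\ell}a\cdot4aM+\frac{\mathbb E_x[|W_u|;B]}a\cdot CaM^2s^{-1/2}\le C\ell^2M^2s^{-1/2}.$$

**(iii) Case $u<\kappa<\infty$ and $T_{\theta+2\ell}\le\kappa+s$.** By Lemmas 5.1(i) and 5.2, outside a negligible event,
$$\varrho^K_{b\lambda}(x)\le F_{\theta+\eta}\le\kappa+2s ,$$
so $k(x)\le\kappa-u$. On $U_\kappa$, we then have $g_K(x,\cdot)\ge g(x,\cdot)-u\ge k(x)$. Hence
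$$\int_K\big(k(x)-g_K(x,\cdot)\big)^+d\mu\le\kappa\,\mu(U_{s/2}\setminus U_\kappa).$$

The potential stays above $\ell$ on $[s/2,\kappa)$. By (3.6), the mean of the right-hand side on $\{\kappa<\infty\}$ is at most $Ce^{-\gamma\ell}\,\mathbb E_x[\kappa^2;\kappa<\infty]$. This is negligible by (3.1), because a finite $\kappa$ precedes the time at which $I_{s/2}$ is attained. So in this case $x\in S_K$, outside a negligible event.

Since $\ell^2M^2s^{-1/2}\to0$, this proves (7.1). $\square$

## 8. Spectrum: proofs of Theorems 2.1 and 2.2, and of Corollary 2.3

We first check that cutting along the grid has no effect. Let $\mathcal G_0:=\bigoplus_K\mathcal G_K$. The operator $\mathcal G_D-\mathcal G_0$ has a positive semi-definite kernel, continuous off the grid. By (5.2), its trace $\mathsf t$ is at most $\frac1\pi\int d(x)\,\mu(dx)$.

Central points contribute at most $s\mu(D)$ to this bound, and the others contribute a term of negligible mean. As $sa\to0$, Lemma 3.4 shows that $\mathsf t\to0$ in probability. Using also Lemma 5.1(i), we have
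$$\|\mathcal G_D-\mathcal G_0\|\le\mathsf t\to0,\qquad\Big|Y(D)-\sum_KY(K)\Big|\le\mathsf t . \tag{8.1}$$

We also need a continuity theorem for Stieltjes transforms.

**Lemma 8.1.** *Let $\nu_j$ be random measures on $[0,\infty)$, and let $X$ be a finite random variable. Assume that, for all $0<p<p'$,*
$$\int\Big(\frac1{p+t}-\frac1{p'+t}\Big)\nu_j(dt)\to X\log\frac{p'}p\qquad\text{in probability}.$$
*Then $\int\varphi\,d\nu_j\to X\int_0^\infty\varphi(t)\,dt$ in probability, for every bounded, compactly supported, almost everywhere continuous Borel function $\varphi$ on $[0,\infty)$.*

*Proof.* Passing to subsequences, we may assume almost sure convergence for rational $p,p'$. Consider the measures $(1+t)^{-2}\nu_j(dt)$ on the compact space $[0,\infty]$. By assumption, their integrals against $\frac{1+t}{p+t}$, for rational $p\ne1$, converge to those of $X(1+t)^{-2}dt$.

Taking $p=2$ shows that their masses are bounded. The closed linear span of these test functions contains the constants and all the functions $\frac1{p+t}$, so it is $C[0,\infty]$. The measures therefore converge weakly. $\square$

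*Proof of Theorem 2.1.* Let $\gamma\uparrow2$ and $\lambda\to\infty$, with $b$ fixed. Put
$$Y'_K:=\chi_K\min\{Y(K),\ \lambda^{-1}+a\}.$$
By Proposition 2.5, the sum $\sum_K(\chi_KY(K)-Y_K')$ tends to $0$ in probability, and so does its conditional mean given $\mathscr F$. By Proposition 2.4 and Lemma 4.2,
$$\sum_K\mathbb E[Y'_K\,|\,\mathscr F]\to\mathsf m(D)\log b\qquad\text{in probability}.$$

Given $\mathscr F$, the $Y_K'$ are independent and bounded by $\lambda^{-1}+a\to0$. The conditional variance of their sum therefore tends to $0$. Since $\mathbb P(\mu(D)\le1)\to1$, it follows from (8.1) that
$$Y_{\lambda,b}(D)\to\mathsf m(D)\log b\qquad\text{in probability}.$$

Now take $\gamma=\gamma_j$, $\lambda=pE_j$ and $b=p'/p$. The last display is then the hypothesis of Lemma 8.1 for $\nu_j:=E_j^{-1}\sum_n\delta_{\lambda_n/E_j}$, with $X=\mathsf m(D)$. The choice $\varphi=\mathbf 1_{[0,1]}$ gives the theorem. $\square$

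*Proof of Theorem 2.2.* Let $\Pi_K:=\sum_n\delta_{(\lambda_n(K),x_K)}$ and $\Pi:=\sum_K\Pi_K$. We first prove that $\Pi$ converges to the Poisson process.

**(i) The intensity.** Let $\psi\ge0$ be continuous on $\overline D$. By Proposition 2.4 and Lemma 4.2, for fixed $\lambda$ and $b$,
$$\sum_K\psi(x_K)\,\mathbb E[\chi_KY(K)\,|\,\mathscr F]\to\mathsf m(\psi)\log b,\qquad\max_K\mathbb E[\chi_KY(K)\,|\,\mathscr F]\to0, \tag{8.2}$$
in probability. By Lemma 8.1,
$$\sum_K\mathbb E[\chi_K\Pi_K\,|\,\mathscr F]\to dt\otimes\mathsf m\qquad\text{vaguely on }[0,\infty)\times\overline D,\text{ in probability}. \tag{8.3}$$

**(ii) Multiple points.** Fix $E>0$, and let $N_K$ be the number of eigenvalues of $K$ in $[0,E]$. Take $\lambda:=10E$ and $b:=10$. Each of these eigenvalues contributes at least $\frac4{5\lambda}$ to $Y(K)$. Hence, for small $a$,
$$N_K\le2\lambda Y(K),\qquad N_K\mathbf 1_{\{N_K\ge2\}}\le5\lambda\big(Y(K)-\lambda^{-1}-a\big)^+ .$$
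By (8.2) and Proposition 2.5, in probability,
$$\max_K\mathbb E[\chi_KN_K\,|\,\mathscr F]\to0,\qquad\sum_K\mathbb E\big[\chi_KN_K\mathbf 1_{\{N_K\ge2\}}\,\big|\,\mathscr F\big]\to0 . \tag{8.4}$$

**(iii) The Laplace functional.** Let $\varphi\ge0$ be continuous and supported in $[0,E]\times\overline D$. Put $\xi_K:=\chi_K(1-e^{-\Pi_K(\varphi)})$. Then $\xi_K\le\chi_KN_K$, and
$$\big|\xi_K-\chi_K\Pi_K(1-e^{-\varphi})\big|\le\chi_KN_K\mathbf 1_{\{N_K\ge2\}}.$$
By conditional independence, (8.3) and (8.4),
$$\mathbb E\Big[\prod_K(1-\xi_K)\,\Big|\,\mathscr F\Big]=\prod_K\big(1-\mathbb E[\xi_K\,|\,\mathscr F]\big)\to\exp\Big(-\iint(1-e^{-\varphi})\,dt\,d\mathsf m\Big)$$
in probability. On $\{\mu(D)\le1\}$, we have $\prod_K(1-\xi_K)=e^{-\Pi(\varphi)}$.

As $\gamma\uparrow2$, the grids are nested and their mesh tends to $0$, so the $\sigma$-fields $\mathscr F$ increase to $\sigma(h)$. For a bounded $\sigma(h)$-measurable variable $X$, we thus have $\mathbb E[X\,|\,\mathscr F]\to X$ in $L^1$. It follows that
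$$\mathbb E\big[Xe^{-\Pi(\varphi)}\big]\to\mathbb E\Big[X\exp\Big(-\iint(1-e^{-\varphi})\,dt\,d\mathsf m\Big)\Big].$$
So $\Pi$ converges in law to $\sum_n\delta_{(\lambda_n^*,x_n^*)}$, jointly with $h$. The test functions need not vanish at energy $0$, so the points converge in increasing order of energy.

**(iv) Removing the grid.** Fix $n$. The limiting energies are positive, finite and distinct. Hence, with probability tending to $1$, the $n$-th largest eigenvalue of $\mathcal G_0$ is simple, and its eigenfunction is supported in a single cell. Its distance to the rest of the spectrum is bounded below in probability.

By (8.1) and the min-max principle, this eigenvalue differs from $1/\lambda_n$ by at most $\mathsf t$. The spectral gap and (8.1) then show that its normalized eigenfunction differs from $\pm f_n$ by a term that tends to $0$ in $L^2(\mu)$, in probability. Since the diameters of the cells tend to $0$, the theorem follows. $\square$

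*Proof of Corollary 2.3.* By Lemma 3.4, $c_\gamma\mu_\gamma(D)\to\mathsf m(D)$ in probability. By Theorem 2.2, the normalized gaps converge, jointly with $h$, to the variables $\mathsf m(D)(\lambda^*_n-\lambda^*_{n-1})$, where $\lambda_0^*:=0$. Given $h$, these are independent standard exponential variables. $\square$
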